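# Second-order asymptotics for the two-dimensional random matching problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the optimal matching, with quadratic cost, of two independent samples of $N$ uniform points on a surface of unit area. We show that its expected cost is $\frac1{2\pi}\log N$ plus a constant, up to an algebraically small error. This was conjectured by Caracciolo, Lucibello, Parisi and Sicuro. The constant is the sum of a universal number and an explicit spectral invariant of the surface. The result extends to nonuniform densities and to the semi-discrete problem. The proof is a renormalization argument: we localize the cost with an infrared cutoff, compute the contribution of the discarded wavelengths, and obtain a recurrence with summable errors.

**Contents.** 1. Introduction. 2. Preliminary estimates. 3. The response to long wavelengths. 4. Infrared cutoffs. 5. Sharp asymptotics for the renormalized cost.

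## 1. Introduction

### 1.1. The constant term in the matching cost

We are interested in the large-$N$ behavior of

$$
\mathsf E_N=\mathbb E\Big[\min_{p}\sum_{i=1}^N d(X_i,Y_{p(i)})^2\Big],\tag{1.1}
$$

where the $X_i$ and $Y_i$ are independent points with law $m$ on a surface $M$, the distance on $M$ is $d$, and $p$ ranges over the permutations of $\{1,\dots,N\}$. Dimension two is critical for this problem. Every dyadic length scale between $N^{-1/2}$ and $1$ contributes the same amount to (1.1), so that $\mathsf E_N$ diverges logarithmically. For the unit flat torus, Caracciolo, Lucibello, Parisi and Sicuro [CLPS14] conjectured that

$$
\mathsf E_N=\frac1{2\pi}\log N+\text{constant}+o(1).\tag{1.2}
$$

It was later predicted in [BCC+21] that the second term depends on the surface only through the regularized trace of the inverse Laplacian. We prove both predictions, in the following setting.

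**Assumption 1.1.** The space $M$ is a smooth, closed, connected Riemannian surface, or a compact convex planar domain with smooth boundary, or a rectangle. Its area measure is $dx$ and its area is $|M|$. The probability measure $m=\rho\,dx$ has a smooth, positive density, which is constant if $M$ is a rectangle.

Fix $q\in\{1,2,\dots\}\cup\{\infty\}$ and set $\sigma:=1+1/q$. Let $\mu$ be the empirical measure of $X_1,\dots,X_N$ and $\nu$ that of $Y_1,\dots,Y_{qN}$, with $\nu:=m$ if $q=\infty$. With $W$ denoting the quadratic Wasserstein distance, put

$$
\mathsf E_N:=N\,\mathbb E\big[W^2(\mu,\nu)\big].
$$

For $q=1$ this agrees with (1.1), by Birkhoff's theorem. The case $q=\infty$ is the *semi-discrete* problem.

Let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $-\mathcal L$, where $\mathcal L=\rho^{-1}\nabla\cdot\rho\nabla$, with Neumann conditions if $M$ has a boundary. The regularized trace of $(-\mathcal L)^{-1}$ is

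$$
\mathfrak m:=\lim_{s\downarrow1}\Big(\sum_{k\ge1}\lambda_k^{-s}-\frac{|M|}{4\pi(s-1)}\Big).\tag{1.3}
$$

**Theorem A (Second-order asymptotics).** *Let $\gamma=10^{-4}$. There is a real number $c_q$, depending only on $q$, with the following property. For every $(M,m)$ satisfying Assumption 1.1, there exists $C(M,\rho,q)<\infty$ such that, for all $N\ge2$,*

$$
\Big|\mathsf E_N-\frac{\sigma}{4\pi}\int_M\log(N\rho)\,dx-c_q|M|-\sigma\mathfrak m\Big|\le CN^{-\gamma}\log N.\tag{1.4}
$$

For two samples of $N$ uniform points on a surface of unit area, such as the unit square, the theorem gives

$$
\mathsf E_N=\frac1{2\pi}\log N+c_1+2\mathfrak m+O(N^{-\gamma}\log N).
$$

The number $\mathfrak m$ can often be evaluated. For the flat torus $\mathbb C/(\mathbb Z+z\mathbb Z)$ rescaled to unit area, Kronecker's limit formula gives

$$
\mathfrak m=\frac1{2\pi}\Big(\gamma_{\rm E}-\log\big(4\pi(\operatorname{Im}z)^{1/2}|\eta_{\rm D}(z)|^2\big)\Big),
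$$

where $\gamma_{\rm E}$ is Euler's constant and $\eta_{\rm D}$ is Dedekind's function. We have no closed formula for $c_q$, and we have not tried to optimize $\gamma$.

Rigorous work toward (1.2) goes back to Ajtai, Komlós and Tusnády [AKT84], who found the order of growth $\mathsf E_N\asymp\log N$. For uniform points on a closed surface of unit area or on the unit square, Ambrosio, Stra and Trevisan [AST19] identified the leading coefficient:

$$
\mathsf E_N=\frac{\sigma}{4\pi}\log N+o(\log N),\qquad q\in\{1,\infty\}.
$$

This was extended to Lipschitz domains and nonuniform densities in [AGT22]. Ambrosio and Glaudo [AG19] quantified the error, proving

$$
\mathsf E_N=\frac{\sigma}{4\pi}\log N+O\big((\log N\,\log\log N)^{1/2}\big).
$$

For the semi-discrete problem on the flat torus, Goldman, Huesmann and Otto [GHO23] reached

$$
\mathsf E_N=\frac1{4\pi}\log N+O(\log\log N).
$$

Recent papers treat the leading order for other powers of the distance [AGGT26], the influence of boundary conditions on the asymptotic cost [HW26], and the fluctuations of the quadratic cost [FM26].

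To our knowledge, it was not known on any surface, for either problem, that the remainder stays bounded. Theorem A shows that it converges, gives an algebraic rate, and determines how the limit depends on the surface and the density. The predictions of [CLPS14] in higher dimensions are not addressed here.

### 1.2. Quadratic response

The main ingredient of Theorem A is a formula for the change in the cost when a smooth density is added to one of the samples.

We identify a function $f$ with the measure $fm$ and write $\|f\|$ for its norm in $L^2(m)$. Let $\{\phi_k\}$ be an orthonormal basis of real eigenfunctions, with $\phi_0=1$. For a signed measure $\zeta$, put $\zeta_k:=\int\phi_k\,d\zeta$. For measures of zero mass, define

$$
\langle\zeta,\zeta'\rangle_{-1}:=\sum_{k\ge1}\lambda_k^{-1}\zeta_k\zeta_k',\qquad \|\zeta\|_{-1}^2:=\langle\zeta,\zeta\rangle_{-1}.
$$

Throughout the paper,

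$$
\xi:=\mu-\nu,\qquad H:=N^{1/300},\qquad \varepsilon:=H^{-6}.
$$

We let $\mathcal V$ be the span of $\{\phi_k:0<\lambda_k\le H^{12}\}$ and set $\mathcal B:=\{g\in\mathcal V:\|g\|\le HN^{-1/2}\}$.

**Theorem B (Quadratic response).** *There exists $C(M,\rho,q)<\infty$ such that, for $N\ge C$, with probability at least $1-CN^{-10}$,*

$$
\sup_{g\in\mathcal B}\,N\Big|W^2(\mu+\varepsilon+g,\nu+\varepsilon)-W^2(\mu,\nu)-2\langle\xi,g\rangle_{-1}-\|g\|_{-1}^2\Big|\le CH^{-1}.\tag{1.5}
$$

The background density $\varepsilon$ keeps the measures positive. We will apply (1.5) to functions $g$ which depend on the samples, so the supremum is needed.

### 1.3. Heuristic arguments for the expansion

The argument of [CLPS14] linearizes the Monge–Ampère equation and replaces $W^2(\mu,\nu)$ by $\|\xi\|_{-1}^2$. Since $N\mathbb E[\xi_k^2]=\sigma$, this suggests that $\mathsf E_N\approx\sigma\sum_k\lambda_k^{-1}$. Truncating the divergent sum at $\lambda_k\approx N$ produces the logarithm. The constant term depends on the truncation, which takes place at the spacing of the points, where the linearization is invalid.

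We avoid computing anything at that scale by following the renormalization scheme of Armstrong, Bou-Rabee and Kuusi [ABK24] for diffusion in a critically correlated incompressible drift. They compare the effective diffusivities at two infrared cutoffs. The intervening wavelengths are nearly constant on small scales, and their coarse-graining commutes exactly with the addition of a constant antisymmetric matrix. The increment between the cutoffs is therefore given by the energy of a Poisson equation, however complicated the small scales are.

The matching problem has a comparable invariance. Translating one sample changes $|x-y|^2$ by a function of $x$ plus a function of $y$, and so leaves the optimal matching unchanged. Thus wavelengths longer than $\lambda^{-1/2}$, for $\lambda\ll N$, should contribute exactly their linearized energy. What remains should be a local quantity, depending only on the ratio of the cutoff length to the spacing of the points. For uniform points on a surface of unit area, this reads

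$$
\mathsf E_N\approx e(N/\lambda)+\sigma\sum_{k\ge1}\Big(\frac1{\lambda_k}-\frac1{\lambda_k+\lambda}\Big)\approx e(N/\lambda)+\frac\sigma{4\pi}\log\lambda+\sigma\mathfrak m,
$$

for an unknown function $e$. Doubling both $N$ and $\lambda$ eliminates $e$ and gives $\mathsf E_{2N}-\mathsf E_N\approx\frac\sigma{4\pi}\log2$. If the errors are summable along dyadic values of $N$, then (1.2) follows.

The obstacle is that the invariance concerns *moving* the points, whereas a local cutoff works by *adding and removing mass*. For atomic measures these operations differ. If $\mu=\nu$ is a lattice, for example, then the cost of a small flux through it is linear in the flux rather than quadratic. Theorem B says that for random points the two operations have nearly the same effect.

### 1.4. An outline of the rigorous proof

*Step one: the response formula.* In Section 3 we compute deterministically how the cost changes when $\mu$ is moved by a smooth gradient flow. We then let the points diffuse for a short time, which barely changes the cost. The moved and unmoved points can now be coupled so that almost all of them coincide, and their difference is close to a smooth density in $H^{-1}$. This proves Theorem B.

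*Step two: the infrared cutoff.* In Section 4.1 we define a cost $F_\lambda$ in which mass may be created at a quadratic price. Theorem B reduces the comparison of $F_\lambda$ with $W^2$ to the minimization of a quadratic form.

*Step three: localization.* In Section 4.2 we show that $F_\lambda$ is almost additive over cells much larger than $\lambda^{-1/2}$. The contribution of each cell is given by a Poisson model on the unit square.

*Step four: the recurrence.* In Section 5 we compare different values of $N$, and then different surfaces, with the same Poisson model.

No result of [ABK24] is used, only its strategy. Several other ideas have earlier sources. Heat regularization combined with $H^{-1}$ estimates comes from [AST19], and Lemma 2.2 is due to Peyre [Pey18]. Lemma 3.1 is in the spirit of the quasi-orthogonality estimates of [GHO21, GHO23]. Lemma 2.3 is a standard consequence of the Lyons–Zheng decomposition [LZ88]. The functional $F_\lambda$ is a variant of Benamou's unbalanced transport cost [Ben03], and it plays the role of the massive term in stochastic homogenization. For subadditivity arguments in matching problems, see [BB13, GT21].

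### 1.5. Notation

The constants $C,c>0$, and those implicit in $O(\cdot)$, depend on $(M,\rho,q)$ and may change from line to line. We assume that $N$ is large in terms of these data, which is no loss in Theorem A. We write

$$
\ell:=\log N,\qquad \tau:=N^{-2},
$$

and we note that $N^{1/2}=H^{150}$. The semigroup $P_t=e^{t\mathcal L}$ has kernel $p_t$ with respect to $m$. The push-forward of $\alpha$ by $\Phi$ is $\Phi_\#\alpha$. The empirical measure of $\mathbf x\in M^N$ is $\mu_{\mathbf x}$, and $M^N$ carries the distance $(\sum_id(x_i,x_i')^2)^{1/2}$.

## 2. Preliminary estimates

### 2.1. The heat semigroup

We use the following classical facts. For $t\in(0,1]$, $x\in M$ and $k\ge0$,

$$
\Big|\sum_{k\ge0}e^{-\lambda_kt}-\frac{|M|}{4\pi t}\Big|\le Ct^{-1/2},\tag{2.1}
$$

$$
p_t(x,x)\le Ct^{-1},\qquad\int d(x,y)^2p_t(x,y)\,dm(y)\le Ct,\tag{2.2}
$$

$$
\|\phi_k\|_{C^3}\le C(1+\lambda_k)^{5/2}.\tag{2.3}
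$$

These follow from the heat trace expansion [Gil95], the Gaussian upper bound [Dav89], and elliptic regularity with Sobolev embedding, respectively. For a rectangle they follow from the explicit formulas.

By (2.1), for $\Lambda\ge1$ at most $C\Lambda$ eigenvalues lie in $[0,\Lambda]$. By (2.2),

$$
\sum_{k\ge0}\frac{e^{-2\tau\lambda_k}\phi_k(x)^2}{1+\lambda_k}=\int_0^\infty e^{-s}p_{s+2\tau}(x,x)\,ds\le C\ell.\tag{2.4}
$$

In particular, $\|P_\tau(\delta_x-m)\|_{-1}^2\le C\ell$ for every $x\in M$.

**Lemma 2.1.** *The limit (1.3) exists and, for $\lambda\ge1$,*

$$
\sum_{k\ge1}\frac{\lambda}{\lambda_k(\lambda_k+\lambda)}=\frac{|M|}{4\pi}\log\lambda+\mathfrak m+O(\lambda^{-1/2}).
$$

*Proof.* Write $\sum_{k\ge1}e^{-\lambda_kt}=\frac{|M|}{4\pi t}e^{-t}+\Theta(t)$. By (2.1) and $\lambda_1>0$, we have $|\Theta(t)|\le Ct^{-1/2}e^{-ct}$. Integrating against $t^{s-1}/\Gamma(s)$ and letting $s\downarrow1$ shows that $\mathfrak m=\int_0^\infty\Theta$. Integrating against $1-e^{-\lambda t}$ shows that the sum in the statement equals

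$$
\frac{|M|}{4\pi}\log(1+\lambda)+\mathfrak m-\int_0^\infty e^{-\lambda t}\Theta(t)\,dt.\qquad\square
$$

### 2.2. Transport inequalities

For finite measures $\alpha,\beta$ of equal mass, $W^2(\alpha,\beta)$ is the infimum of $\int d^2\,d\Gamma$ over measures $\Gamma$ with marginals $\alpha$ and $\beta$. The triangle inequality holds for $W$, and

$$
W^2(s\alpha,s\beta)=sW^2(\alpha,\beta),\qquad W^2(\alpha+\alpha',\beta+\beta')\le W^2(\alpha,\beta)+W^2(\alpha',\beta').
$$

In particular, adding the same measure to both arguments does not increase $W$. We use these properties without comment.

If $\alpha,\beta$ are probability measures, then replacing the background $\varepsilon$ by $\varepsilon\alpha$ in one argument and by $\varepsilon\beta$ in the other gives

$$
0\le W(\alpha,\beta)-W(\alpha+\varepsilon,\beta+\varepsilon)\le\varepsilon^{1/2}\big(W(\alpha,m)+W(\beta,m)\big).\tag{2.5}
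$$

By (2.2), every measure $\alpha$ of mass at most one satisfies

$$
W(\alpha,P_\tau\alpha)\le CN^{-1}.\tag{2.6}
$$

**Lemma 2.2** ([Pey18])**.** *Let $u,v\in L^2(m)$ have equal mass, with $u\ge\theta>0$ and $v\ge0$. Then*

$$
W(u,v)\le2\theta^{-1/2}\|u-v\|_{-1}.
$$

*Proof.* Solve $-\mathcal Lh=v-u$. The densities $u_s=(1-s)u+sv\ge(1-s)\theta$ satisfy the continuity equation with velocity $\nabla h/u_s$. By the Benamou–Brenier formula,

$$
W(u,v)\le\int_0^1\Big(\int\frac{|\nabla h|^2}{u_s}\,dm\Big)^{1/2}ds\le2\theta^{-1/2}\|\nabla h\|=2\theta^{-1/2}\|u-v\|_{-1}.\qquad\square
$$

### 2.3. Concentration

Let $\mathbf P_t:=P_t^{\otimes N}$ and $\mathbf X:=(X_1,\dots,X_N)$.

**Lemma 2.3.** *If $G:M^N\to\mathbb R$ is $L$-Lipschitz, then, for all $t,u>0$,*

$$
\mathbb P\big[|G(\mathbf X)-\mathbf P_tG(\mathbf X)|>u\big]\le2\exp\big(-u^2/(4tL^2)\big).
$$

*Proof.* Let $(\mathbf Z_s)_{s\le t}$ be the stationary reversible diffusion with semigroup $\mathbf P_s$ and $\mathbf Z_0=\mathbf X$. The Lyons–Zheng decomposition ([LZ88]; see [FOT11, Section 5.7]) states that

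$$
G(\mathbf Z_t)-G(\mathbf Z_0)=\tfrac12(I_t-I_t').
$$

Here $I$ and $I'$ are continuous martingales started at zero, for the forward and the time-reversed filtrations respectively. At time $t$, each has quadratic variation $2\int_0^t|\nabla G|^2(\mathbf Z_s)\,ds\le2tL^2$. By the Cauchy–Schwarz inequality,

$$
\mathbb E\exp\big(\theta(G(\mathbf Z_t)-G(\mathbf Z_0))\big)\le\exp(\theta^2tL^2),\qquad\theta\in\mathbb R.
$$

By Jensen's inequality conditionally on $\mathbf Z_0$, the same bound holds for $\mathbf P_tG(\mathbf X)-G(\mathbf X)$. Chernoff's bound finishes the proof. $\square$

Let $S$ be the Markov kernel which spreads a unit mass at $x$ over the ball $B(x,N^{-1/2})$, uniformly with respect to $m$. Let $\mathcal G$ be the event that

$$
W(\mu,m)+W(\nu,m)\le\frac{\ell^2}{\sqrt N},\qquad\max_{\lambda_k\le H^{12}}|\xi_k|\le\frac{\ell^2}{\sqrt N},\qquad\|S\mu\|_\infty+\|S\nu\|_\infty\le\ell^2.\tag{2.7}
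$$

**Lemma 2.4.** *We have $\mathbb P[\mathcal G^c]\le CN^{-10}$. Moreover, for every $N\ge1$,*

$$
\mathbb E\big[(NW^2(\mu,m))^2\big]\le C\log^2(2+N).\tag{2.8}
$$

*Proof.* By (2.6) and Lemma 2.2, $W(\mu,m)\le CN^{-1}+2\|P_\tau(\mu-m)\|_{-1}$. Independence and (2.4) then give $N\mathbb E W^2(\mu,m)\le C\ell$.

The function $\mathbf x\mapsto\sqrt N\,W(\mu_{\mathbf x},m)$ is $1$-Lipschitz, and $m^{\otimes N}$ has spectral gap $\lambda_1$. This function therefore exceeds its mean by $u$ with probability at most $Ce^{-cu}$; see [Led01, Section 3.1]. This proves (2.8) and controls the first condition in (2.7), the argument for $\nu$ being the same.

The second condition follows from Bernstein's inequality and a union bound, since $\|\phi_k\|=1$ and $\|\phi_k\|_\infty\le CH^{30}$ for the indices concerned.

For the third, choose $CN$ balls of radius $2N^{-1/2}$ such that every ball of radius $N^{-1/2}$ lies in one of them. Then $\|S\mu\|_\infty$ is at most $C$ times the largest number of sample points in one of these balls. Each contains $j$ or more points with probability at most $C^j/j!$, and a union bound concludes. The same applies to $\nu$ if $q<\infty$, and $\|Sm\|_\infty\le C$. $\square$

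## 3. The response to long wavelengths

In this section we prove Theorem B. Given $g\in\mathcal B$, let $h\in\mathcal V$ solve $-\mathcal Lh=g$. Let $\Phi_s$ be the flow of $\nabla h$ and put $\Phi:=\Phi_1$. By the Neumann condition, $\Phi_s$ maps $M$ bijectively onto itself. By (2.3) and $\dim\mathcal V\le CH^{12}$,

$$
\eta:=\|h\|_{C^3}\le CH^{24}\|g\|\le CH^{25}N^{-1/2}.\tag{3.1}
$$

In particular, $\Phi$ is $2$-Lipschitz and $\|g\|_\infty\le C\eta\le\varepsilon/2$.

### 3.1. Moving the points

The first lemma is the approximate invariance described in Section 1.3.

**Lemma 3.1.** *For all probability measures $\alpha,\beta$ on $M$,*

$$
\Big|W^2(\Phi_\#\alpha,\beta)-W^2(\alpha,\beta)-2\int h\,d(\alpha-\beta)-\int|\nabla h|^2d\alpha\Big|\le C\eta\big(W^2(\alpha,\beta)+\eta^2\big).
$$

*Proof.* We claim that, for all $x,y\in M$,

$$
\big|d(\Phi(x),y)^2-d(x,y)^2-2(h(x)-h(y))-|\nabla h(x)|^2\big|\le C\eta\big(d(x,y)^2+\eta^2\big).\tag{3.2}
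$$

The left side is always $O(\eta)$, so we may assume that $D:=d(x,y)$ is smaller than a fixed constant. Then $u:=d(\cdot,y)^2$ is smooth along the trajectory $s\mapsto\Phi_s(x)$, $s\in[0,1]$. On this trajectory, $|\nabla u|\le C(D+\eta)$ and $\nabla^2u=2\,\mathrm{Id}+O(D+\eta)$.

Let $v(s):=u(\Phi_s(x))$. Taylor's formula for $h$ along the geodesic from $x$ to $y$ gives

$$
v'(0)=-2\nabla h(x)\cdot\exp_x^{-1}(y)=2(h(x)-h(y))+O(\eta D^2).
$$

Furthermore,

$$
v''(s)=\nabla^2u(\nabla h,\nabla h)+\nabla^2h(\nabla h,\nabla u)=2|\nabla h(x)|^2+O\big(\eta^2(D+\eta)\big).
$$

Since $\eta D\le D^2+\eta^2$, this proves (3.2).

The map $(x,y)\mapsto(\Phi(x),y)$ induces a bijection between the couplings of $(\alpha,\beta)$ and those of $(\Phi_\#\alpha,\beta)$. The integral of $2(h(x)-h(y))+|\nabla h(x)|^2$ is the same for all couplings of $(\alpha,\beta)$. We integrate the two bounds in (3.2) and take infima, using that $C\eta<1$. $\square$

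### 3.2. Exchanging a displacement for a density

**Lemma 3.2.** *For each $g\in\mathcal B$, there is an event of probability at most $4\exp(-H^{13}/16)$ outside of which, on $\mathcal G$,*

$$
\sqrt N\,\big|W(\Phi_\#\mu+\varepsilon,\nu+\varepsilon)-W(\mu+\varepsilon+g,\nu+\varepsilon)\big|\le3H^{-2}.\tag{3.3}
$$

*Proof.* We condition on $\nu$, which is independent of $\mathbf X$, and set $t:=H^{-17}$.

*Step 1. Reduction to a deterministic estimate.* The functions

$$
G_1(\mathbf x):=\sqrt N\,W(\Phi_\#\mu_{\mathbf x}+\varepsilon,\nu+\varepsilon),\qquad G_2(\mathbf x):=\sqrt N\,W(\mu_{\mathbf x}+\varepsilon+g,\nu+\varepsilon)
$$

are $2$-Lipschitz. By Lemma 2.3, we have $|G_j-\mathbf P_tG_j|(\mathbf X)\le H^{-2}$ for $j=1,2$, except with the probability stated in the lemma. It remains to show that

$$
|\mathbf P_tG_1(\mathbf x)-\mathbf P_tG_2(\mathbf x)|\le CH^{-8}\qquad\text{whenever }W(\mu_{\mathbf x},m)\le\ell^2N^{-1/2}.\tag{3.4}
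$$

Fix such an $\mathbf x$.

*Step 2. The action of the flow on smooth densities.* The generator of the group $(\Phi_s)_\#$, acting on densities with respect to $m$, is $\mathcal Au=gu-\nabla h\cdot\nabla u$. For $s\in[0,1]$, the norm of $(\Phi_s)_\#$ on $L^\infty$ is at most $e^{\|g\|_\infty}$. Taylor's formula in $s$ therefore gives

$$
\|\Phi_\#u-u\|_\infty\le C\eta\|u\|_{C^1},\qquad\|\Phi_\#u-u-\mathcal Au\|_\infty\le C\eta^2\|u\|_{C^2}.\tag{3.5}
$$

By (2.3) and the eigenvalue count,

$$
\sum_ke^{-\lambda_kt}\|\phi_k\|_{C^3}^2\le Ct^{-6}=CH^{102}.
$$

Hence $\|p_t(x,\cdot)\|_{C^2}\le CH^{102}$. By (3.1) and (3.5),

$$
\|\Phi_\#p_t(x,\cdot)-p_t(x,\cdot)\|_\infty\le CH^{127}N^{-1/2}\qquad\text{for every }x\in M.\tag{3.6}
$$

Now take $u:=P_t\mu_{\mathbf x}$. Since $|(\mu_{\mathbf x}-m)_k|\le\|\nabla\phi_k\|_\infty W(\mu_{\mathbf x},m)$, the same summation gives $\|u-1\|_{C^2}\le CH^{103}N^{-1/2}\le1$. As $\mathcal A1=g$, we deduce from (3.5) that

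$$
\|\Phi_\#u-u-g\|_\infty\le C\eta^2+\|\mathcal A(u-1)\|_\infty\le CH^{128}N^{-1}.\tag{3.7}
$$

*Step 3. The coupling.* Let $(U_i,V_i)$, $i\le N$, be independent pairs such that $U_i$ has density $\Phi_\#p_t(x_i,\cdot)$ and $V_i$ has density $p_t(x_i,\cdot)$. By (3.6), we may choose them so that

$$
\mathbb P[U_i\ne V_i]\le CH^{127}N^{-1/2}.
$$

With expectations taken over these pairs only,

$$
\mathbf P_tG_1(\mathbf x)=\sqrt N\,\mathbb EW(\mu_{\mathbf U}+\varepsilon,\nu+\varepsilon),\qquad\mathbf P_tG_2(\mathbf x)=\sqrt N\,\mathbb EW(\mu_{\mathbf V}+\varepsilon+g,\nu+\varepsilon).
$$

Put $Z:=P_\tau(\mu_{\mathbf U}-\mu_{\mathbf V})-g$. By the triangle inequality, (2.6) and Lemma 2.2,

$$
|\mathbf P_tG_1(\mathbf x)-\mathbf P_tG_2(\mathbf x)|\le\sqrt N\,\mathbb EW(\mu_{\mathbf U}+\varepsilon,\mu_{\mathbf V}+\varepsilon+g)\le CN^{-1/2}+2H^3\sqrt N\,\mathbb E\|Z\|_{-1}.\tag{3.8}
$$

We have $\mathbb EZ=P_\tau(\Phi_\#u-u-g)+(P_\tau g-g)$ and $\|P_\tau g-g\|\le\tau H^{12}\|g\|$. Thus (3.7) gives

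$$
\|\mathbb EZ\|_{-1}\le CH^{128}N^{-1}.
$$

By independence and (2.4),

$$
\mathbb E\|Z-\mathbb EZ\|_{-1}^2\le\frac1{N^2}\sum_{i=1}^N\mathbb E\|P_\tau(\delta_{U_i}-\delta_{V_i})\|_{-1}^2\le\frac{C\ell}{N}\max_i\mathbb P[U_i\ne V_i]\le CH^{128}N^{-3/2}.
$$

The right side of (3.8) is therefore at most $CH^{131}N^{-1/2}+CH^{67}N^{-1/4}\le CH^{-8}$. This is (3.4). $\square$

### 3.3. Proof of Theorem B

Choose an $N^{-2}$-net of $\mathcal B$ in $L^2(m)$ with at most $(3N^2)^{\dim\mathcal V}\le\exp(CH^{12}\ell)$ elements. By Lemmas 2.4 and 3.2, with probability at least $1-CN^{-10}$, the event $\mathcal G$ occurs and (3.3) holds at every point of the net. We work on this event.

Let $g$ belong to the net. We have $\int h\,d\xi=\langle\xi,g\rangle_{-1}$ and

$$
\Big|\int|\nabla h|^2d\mu-\|g\|_{-1}^2\Big|=\Big|\int|\nabla h|^2d(\mu-m)\Big|\le C\eta^2W(\mu,m).
$$

Lemma 3.1, (2.7) and (3.1) therefore yield

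$$
N\big|W^2(\Phi_\#\mu,\nu)-W^2(\mu,\nu)-2\langle\xi,g\rangle_{-1}-\|g\|_{-1}^2\big|\le CH^{-75}.\tag{3.9}
$$

Taking $\alpha=\beta=\mu$ in Lemma 3.1 gives $W(\Phi_\#\mu,\mu)\le CHN^{-1/2}$. The same bound then holds for $W(\Phi_\#\mu,m)$ and $W(\Phi_\#\mu,\nu)$. By (2.5) and (3.3),

$$
\sqrt N\,\big|W(\Phi_\#\mu,\nu)-W(\mu+\varepsilon+g,\nu+\varepsilon)\big|\le CH^{-2}.
$$

The squares of these two distances thus differ by at most $CH^{-1}N^{-1}$. Together with (3.9), this proves the bound in (1.5) on the net.

By Lemma 2.2, the map $g\mapsto W^2(\mu+\varepsilon+g,\nu+\varepsilon)$ is $CH^3$-Lipschitz on $\mathcal B$. By (2.7), the map $g\mapsto2\langle\xi,g\rangle_{-1}+\|g\|_{-1}^2$ is $C$-Lipschitz on $\mathcal B$. Passing from the net to all of $\mathcal B$ therefore adds at most $CH^3N^{-1}$ to the left side of (1.5). $\square$

## 4. Infrared cutoffs

Let $\lambda>0$, let $U\subseteq M$ be open, and let $\alpha,\beta$ be finite measures on $U$, possibly of different masses. We define

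$$
F_\lambda(\alpha,\beta;U):=\inf\Big\{W^2(\alpha+f,\beta+f')+\lambda^{-1}\big(\|f\|^2+\|f'\|^2\big)\Big\}.\tag{4.1}
$$

The infimum is over nonnegative $f,f'\in L^2(m)$ which vanish outside $U$ and make the two masses equal. We omit $U$ when $U=M$.

By scaling or adding competitors, we obtain

$$
F_\lambda(s\alpha,s\beta)\le F_\lambda(\alpha,\beta)\quad\text{for }s\in[0,1],\tag{4.2}
$$

$$
F_\lambda(\alpha+\alpha',\beta+\beta')^{1/2}\le F_\lambda(\alpha,\beta)^{1/2}+F_\lambda(\alpha',\beta')^{1/2},\tag{4.3}
$$

$$
F_\lambda\Big(\sum_i\alpha_i,\sum_i\beta_i\Big)\le\sum_iF_\lambda(\alpha_i,\beta_i;U_i)\quad\text{for disjoint sets }U_i.\tag{4.4}
$$

The choice $f=f'=0$ shows that $F_\lambda(\mu,\nu)\le W^2(\mu,\nu)$. In computing $F_\lambda(\mu,\nu)$, we may therefore restrict to competitors whose value is at most $W^2(\mu,\nu)$.

### 4.1. The contribution of the long wavelengths

**Proposition 4.1.** *For every $\lambda\in[1,H]$,*

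$$
\mathsf E_N=N\,\mathbb EF_\lambda(\mu,\nu)+\frac{\sigma|M|}{4\pi}\log\lambda+\sigma\mathfrak m+O(\lambda^{-1/2}).
$$

*Proof.* For $g\in\mathcal V$, let

$$
J(g):=2\langle\xi,g\rangle_{-1}+\|g\|_{-1}^2+\lambda^{-1}\|g\|^2.
$$

The minimizer $g^*$ of $J$ has coefficients $g_k^*=-\lambda\xi_k/(\lambda+\lambda_k)$, and

$$
J(g^*)=-\sum_{0<\lambda_k\le H^{12}}\frac{\lambda\,\xi_k^2}{\lambda_k(\lambda_k+\lambda)}.
$$

We first show that, on the intersection of $\mathcal G$ with the event in Theorem B,

$$
N\big|F_\lambda(\mu,\nu)-W^2(\mu,\nu)-J(g^*)\big|\le CH^{-1}.\tag{4.5}
$$

*Step 1. The upper bound in (4.5).* By (2.7),

$$
N\|g^*\|^2\le\ell^4\sum_k\frac{\lambda^2}{(\lambda+\lambda_k)^2}\le C\ell^4\lambda,
$$

so $g^*\in\mathcal B$. Let $f$ and $f'$ be the positive and negative parts of $g^*$. Since $f=g^*+f'$,

$$
W\big((1+\varepsilon)\mu+f,(1+\varepsilon)\nu+f'\big)\le W(\mu+\varepsilon+g^*,\nu+\varepsilon)+\varepsilon^{1/2}\ell^2N^{-1/2}.
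$$

By Theorem B and $J(g^*)\le0$, the first term on the right is at most $C\ell^2N^{-1/2}$. We square, add $\lambda^{-1}\|g^*\|^2$, and use (4.2) and Theorem B. This gives

$$
F_\lambda(\mu,\nu)\le F_\lambda\big((1+\varepsilon)\mu,(1+\varepsilon)\nu\big)\le W^2(\mu,\nu)+J(g^*)+CH^{-1}N^{-1}.
$$

*Step 2. The lower bound in (4.5).* Let $(f,f')$ be a competitor with value at most $W^2(\mu,\nu)$. Then

$$
W(\mu+f,\nu+f')\le\ell^2N^{-1/2},\qquad\|f\|^2+\|f'\|^2\le\lambda\ell^4N^{-1}\le H^2N^{-1}.
$$

Let $\Pi$ be the orthogonal projection onto $\mathbb R\oplus\mathcal V$ and put $g:=\Pi(f-f')$. Since $f$ and $f'$ have equal mass, $g\in\mathcal V$. Since they are nonnegative, $\|g\|^2\le\|f\|^2+\|f'\|^2$. In particular $g\in\mathcal B$.

By (2.3), $\|\Pi f\|_\infty\le CH^{37}N^{-1/2}\le\varepsilon/2$. Also $\|f-\Pi f\|_{-1}\le H^{-6}\|f\|$. Lemma 2.2 gives

$$
W\big(\tfrac\varepsilon2+f,\tfrac\varepsilon2+\Pi f\big)\le CH^{-2}N^{-1/2},
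$$

and the same estimates hold for $f'$. Adding first the nonnegative density $\frac\varepsilon2-\Pi f'$ to both arguments, we find

$$
\begin{aligned}
W(\mu+\varepsilon+g,\nu+\varepsilon)&\le W\big(\mu+\tfrac\varepsilon2+\Pi f,\ \nu+\tfrac\varepsilon2+\Pi f'\big)\\
&\le W(\mu+f,\nu+f')+CH^{-2}N^{-1/2}.
\end{aligned}
$$

After squaring and applying Theorem B, we see that the value of $(f,f')$ is at least $W^2(\mu,\nu)+J(g)-CH^{-1}N^{-1}$. As $J(g)\ge J(g^*)$, this proves (4.5).

*Step 3. Expectations.* The left side of (4.5) is always at most $N^2$, so the exceptional event contributes $O(N^{-8})$ to its mean. We have $N\mathbb E\xi_k^2=\sigma$ for $k\ge1$, and $\sum_{\lambda_k>H^{12}}\lambda\lambda_k^{-2}\le CH^{-11}$. The proposition now follows from Lemma 2.1. $\square$

### 4.2. Localization

We first define the reference model. Given a large integer $T$, set

$$
\delta:=T^{-4\gamma}=T^{-1/2500},\qquad n:=T\delta^4.
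$$

On the square $\square:=(0,1)^2$, define the cutoff function

$$
\chi(z):=\min\big\{1,\big(\delta^{-1}\operatorname{dist}(z,\partial\square)-1\big)_+\big\}.
$$

Let $n\mu^\circ$ and $qn\nu^\circ$ be independent Poisson processes on $\square$ with intensities $n$ and $qn$. If $q=\infty$, let $\nu^\circ$ be Lebesgue measure. Write $F^\circ_a$ for the functional (4.1) on $\square$, formed with the Euclidean distance and Lebesgue measure, and define

$$
e_T(a):=n\,\mathbb EF_a^\circ(\chi\mu^\circ,\chi\nu^\circ),\qquad a\ge1.
$$

This function does not depend on $(M,m)$.

To compare $M$ with this model, we cover most of it by almost Euclidean squares.

**Lemma 4.2.** *For every small $r>0$, there is a finite family of disjoint open sets $Q\subseteq M$, with points $x_Q\in Q$ and diffeomorphisms $\psi_Q:Q\to\square$, such that $m(M\setminus\bigcup Q)\le Cr^{1/2}$ and the following holds. The map $\psi_Q$ pushes $m|_Q$ forward to $r^2$ times Lebesgue measure and, with $s_Q:=r^2/\rho(x_Q)$,*

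$$
d(x,y)^2=\big(1+O(r^{1/2})\big)\,s_Q\,|\psi_Q(x)-\psi_Q(y)|^2,\qquad x,y\in Q.
$$

*Proof.* In the planar case, extend $\rho$ smoothly to a neighborhood of $M$. Divide $M$ into finitely many pieces with piecewise smooth boundaries, each compactly contained in a chart in which $m$ is Lebesgue measure. Such charts are obtained from arbitrary ones by replacing the first coordinate with a primitive of the density in that variable. In these charts the metric tensor has determinant $\rho^{-2}$.

Fill each piece with coordinate squares of side $r^{1/2}$. In each square, make a linear change of variables of determinant one which turns the metric at the center into $\rho^{-1}\mathrm{Id}$. Fill the resulting parallelogram with squares of side $r$. These are the sets $Q$.

Each of the two fillings omits a proportion $O(r^{1/2})$ of the mass. In the final coordinates, the metric equals $\rho(x_Q)^{-1}\mathrm{Id}+O(r^{1/2})$ within distance $Cr$ of $Q$. This region contains the minimizing geodesics between points of $Q$. $\square$

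**Proposition 4.3 (Localization).** *Let $K\ge1$. Suppose that $T$ is large, $T\le N\le2T$ and $K^{-1}\le\lambda\delta^8\le K$. Take the cells of Lemma 4.2 with $r:=(n/N)^{1/2}$. Then*

$$
\Big|N\,\mathbb EF_\lambda(\mu,\nu)-\sum_Qs_Q\,e_T(\lambda s_Q)\Big|\le CT^{-\gamma}\log T.\tag{4.6}
$$

*Moreover, $0\le e_T(a)\le C\log T$ for all $a\ge1$. Here $C$ and the lower bound on $T$ may also depend on $K$.*

*Proof.* Note that $\delta^2/2\le r\le\delta^2$ and $\delta^{1/4}=T^{-\gamma}$. Let $\chi_Q$ equal $\chi\circ\psi_Q$ on $Q$ and zero elsewhere. This function is $C\delta^{-3}$-Lipschitz, and its support lies at distance at least $c\delta^3>N^{-1/2}$ from $M\setminus Q$. Set

$$
\Sigma:=\sum_QF_\lambda(\chi_Q\mu,\chi_Q\nu;Q).
$$

*Step 1. Cutting a transport plan.* We show that

$$
N\mathbb E\Sigma\le N\mathbb EF_\lambda(\mu,\nu)+C\delta\ell^5.\tag{4.7}
$$

Work on $\mathcal G$. Take a competitor $(f,f')$ for $F_\lambda(\mu,\nu)$ with value $E\le\ell^4/N$, and let $\Gamma$ be an optimal coupling of $\mu+f$ and $\nu+f'$. Define

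$$
\Gamma_Q(dx,dy):=\min\{\chi_Q(x),\chi_Q(y)\}\,\Gamma(dx,dy).
$$

The marginals of $\Gamma_Q$ are $(\chi_Q-u_Q)(\mu+f)$ and $(\chi_Q-v_Q)(\nu+f')$. Here $u_Q(x)$ is the conditional mean of $(\chi_Q(x)-\chi_Q(y))_+$ given $x$ under $\Gamma$, and $v_Q$ is defined symmetrically. Both lie between $0$ and $\chi_Q$. Let $u:=\sum_Qu_Q$ and $v:=\sum_Qv_Q$. Since the cells are disjoint, Jensen's inequality gives

$$
\int u^2d\mu+\int v^2d\nu\le C\delta^{-6}E.\tag{4.8}
$$

We add two plans to $\Gamma_Q$: one sends $u_Q\mu$ to $S(u_Q\mu)$, and the other sends $S(v_Q\nu)$ to $v_Q\nu$. Both move mass by at most $N^{-1/2}$. The result is a coupling of $\chi_Q\mu+f_Q$ and $\chi_Q\nu+f_Q'$, where

$$
f_Q:=(\chi_Q-u_Q)f+S(v_Q\nu),\qquad f_Q':=(\chi_Q-v_Q)f'+S(u_Q\mu).
$$

These functions are nonnegative and vanish outside $Q$, so they are competitors in the definition of $\Sigma$.

By (4.8), the total transport cost of the new couplings is at most

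$$
\int d^2\,d\Gamma+CN^{-1}\delta^{-3}E^{1/2}.
$$

For the penalty, we use $\sum_Qf_Q\le f+S(v\nu)$ and $\sum_Qf_Q'\le f'+S(u\mu)$. The Cauchy–Schwarz inequality gives $S(u\mu)^2\le S\mu\cdot S(u^2\mu)$. Hence, by (2.7) and (4.8),

$$
\lambda^{-1}\big(\|S(u\mu)\|^2+\|S(v\nu)\|^2\big)\le C\lambda^{-1}\ell^2\delta^{-6}E\le C\ell^2\delta^2E.
$$

The total penalty thus increases by at most $C\ell\delta E$. We conclude that $N\Sigma\le NE+C\delta\ell^5$ on $\mathcal G$, and we take the infimum over $(f,f')$.

Constant competitors in each cell show that $\Sigma\le Cr^{-4}\le N$ always. Hence (4.7) follows from Lemma 2.4.

*Step 2. Gluing transport plans.* We show that

$$
N\mathbb EF_\lambda(\mu,\nu)\le N\mathbb E\Sigma+C\delta^{1/4}\ell.\tag{4.9}
$$

Let $\theta:=\delta^{1/2}$ and $w:=(1-\theta)(1-\sum_Q\chi_Q)$. Then $0\le w\le1$, $\int w^2dm\le C\delta$, and

$$
1=(1-\theta)\sum_Q\chi_Q+(w+\theta).
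$$

By (4.2)–(4.4),

$$
F_\lambda(\mu,\nu)^{1/2}\le\Sigma^{1/2}+R^{1/2},\qquad R:=F_\lambda\big((w+\theta)\mu,(w+\theta)\nu\big).\tag{4.10}
$$

To estimate $R$, put $\zeta:=P_\tau(w\xi)$ and $g:=-\lambda(\lambda-\mathcal L)^{-1}\zeta$. Then $\zeta+g$ has zero mass, and

$$
\|\zeta+g\|_{-1}^2+\lambda^{-1}\|g\|^2=\sum_{k\ge0}\frac{\zeta_k^2}{\lambda+\lambda_k}.\tag{4.11}
$$

The positive and negative parts $f,f'$ of $g$ form a competitor for $R$. We replace $\theta\mu$ and $\theta\nu$ by $\theta$, smooth $w\mu$ and $w\nu$ using (2.6), and apply Lemma 2.2. This gives

$$
W\big((w+\theta)\mu+f,(w+\theta)\nu+f'\big)\le\theta^{1/2}\big(W(\mu,m)+W(\nu,m)\big)+\frac CN+2\theta^{-1/2}\|\zeta+g\|_{-1}.
$$

We have $N\mathbb E\zeta_k^2\le2e^{-2\tau\lambda_k}\int w^2\phi_k^2\,dm$. By (2.4), the mean of (4.11) is thus at most $C\delta\ell/N$. Using also (2.8), we obtain

$$
N\mathbb ER\le C\theta\ell+C\theta^{-1}\delta\ell\le C\delta^{1/2}\ell.
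$$

By (4.7) and (2.8), $N\mathbb E\Sigma\le C\ell$. Now (4.9) follows from (4.10) and the Cauchy–Schwarz inequality.

*Step 3. Comparison with the Poisson model.* Fix $Q$ and let $a:=\lambda s_Q$, which is of order $\delta^{-4}$ and so exceeds one. Put $\mu^Q:=r^{-2}(\psi_Q)_\#(\mu|_Q)$, and define $\nu^Q$ in the same way. Lemma 4.2 and $Nr^2=n$ give

$$
NF_\lambda(\chi_Q\mu,\chi_Q\nu;Q)=\big(1+O(\delta)\big)\,s_Q\,nF_a^\circ(\chi\mu^Q,\chi\nu^Q).\tag{4.12}
$$

The measure $n\mu^Q$ consists of a binomial number, with parameters $(N,r^2)$, of independent uniform points. A binomial law with success probability $r^2$ is within total variation distance $r^2$ of the Poisson law with the same mean [BH84]. The laws of $(\mu^Q,\nu^Q)$ and $(\mu^\circ,\nu^\circ)$ are therefore within total variation distance $2r^2$.

We claim that, if $(\alpha,\beta)$ is either of these two pairs, then for every $a\ge1$,

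$$
\mathbb E\big[\big(nF_a^\circ(\chi\alpha,\chi\beta)\big)^2\big]\le C\ell^2.\tag{4.13}
$$

For $s\in(0,1)$, the set $\square_s:=\{\chi>s\}$ is a square of side at least $1/2$, and $\chi=\int_0^1\mathbf 1_{\square_s}\,ds$. Let $\alpha_s$ be the restriction of $\alpha$ to $\square_s$, and let $\bar\alpha_s$ be the uniform measure on $\square_s$ with the same mass. Define $\beta_s$ and $\bar\beta_s$ likewise. We use the competitors

$$
f=\int_0^1(\bar\beta_s-\bar\alpha_s)_+\,ds,\qquad f'=\int_0^1(\bar\beta_s-\bar\alpha_s)_-\,ds.
$$

Convexity and the triangle inequality give

$$
F_a^\circ(\chi\alpha,\chi\beta)\le\int_0^1\Big(2W^2(\alpha_s,\bar\alpha_s)+2W^2(\beta_s,\bar\beta_s)+4\big(\alpha(\square_s)-\beta(\square_s)\big)^2\Big)ds.
$$

For the first two terms, we condition on the number of points in $\square_s$ and apply (2.8) on a square. For the third, we use the fourth central moment of a binomial or Poisson variable. This proves (4.13), and with it the bound on $e_T$.

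By (4.13), the total variation bound and the Cauchy–Schwarz inequality,

$$
\big|n\mathbb EF_a^\circ(\chi\mu^Q,\chi\nu^Q)-e_T(a)\big|\le Cr\ell.
$$

We sum (4.12) over $Q$, using $\sum_Qs_Q\le C$, to obtain

$$
N\mathbb E\Sigma=\sum_Qs_Q\,e_T(\lambda s_Q)+O(\delta\ell).
$$

Combining this with (4.7) and (4.9) gives (4.6). $\square$

## 5. Sharp asymptotics for the renormalized cost

Let $\mathsf E_N^{\mathbb T}$ and $\mathfrak m_{\mathbb T}$ refer to the torus $\mathbb R^2/\mathbb Z^2$ with the uniform measure. Define the renormalized cost

$$
c(N):=\mathsf E_N^{\mathbb T}-\frac\sigma{4\pi}\log N-\sigma\mathfrak m_{\mathbb T}.
$$

**Proposition 5.1 (Approximate recurrence).** *For all large $T$ and all $N\in[T,2T]$,*

$$
|c(N)-c(T)|\le CT^{-\gamma}\log T.
$$

*Proof.* Fix $K\ge1$ and a number $a$ with $K^{-1}\le a\delta^4\le K$. Choose $\lambda:=aN/n$. Then $K^{-1}\le\lambda\delta^8\le2K$. Since $8/2500<1/300$, we also have $1\le\lambda\le H$ for large $T$. Both Proposition 4.1 and Proposition 4.3 therefore apply.

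On the torus, $s_Q=n/N$ for every $Q$, and $\sum_Qs_Q=1+O(\delta)$. Hence

$$
\mathsf E_N^{\mathbb T}=e_T(a)+\frac\sigma{4\pi}\log\frac{aN}{n}+\sigma\mathfrak m_{\mathbb T}+O(T^{-\gamma}\log T).
$$

Equivalently,

$$
c(N)=e_T(a)-\frac\sigma{4\pi}\log\frac na+O(T^{-\gamma}\log T),\tag{5.1}
$$

with a constant depending only on $(K,q)$. The first two terms on the right do not depend on $N\in[T,2T]$. Taking $a=\delta^{-4}$ and subtracting the case $N=T$ completes the proof. $\square$

*Proof of Theorem A.* The errors in Proposition 5.1 are summable along $T,2T,4T,\dots$. Thus $c(N)$ is a Cauchy sequence, and its limit $c_q$ satisfies

$$
|c(N)-c_q|\le CN^{-\gamma}\log N.
$$

Substituting this into (5.1) determines the reference model: uniformly for $K^{-1}\le a\delta^4\le K$,

$$
e_T(a)=c_q+\frac\sigma{4\pi}\log\frac na+O(T^{-\gamma}\log T).\tag{5.2}
$$

Now let $(M,m)$ satisfy Assumption 1.1. Take $T:=N$ and $\lambda:=\delta^{-8}$, so that $r=\delta^2$. Then

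$$
\lambda s_Q=\frac{\delta^{-4}}{\rho(x_Q)},\qquad\frac n{\lambda s_Q}=\frac{N\rho(x_Q)}\lambda.
$$

We may apply (5.2) in every cell, with $K$ depending on $\rho$. The cell $Q$ has diameter $O(r)$ and area $(1+O(r))s_Q$, and the cells cover all but $O(\delta)$ of the area of $M$. Proposition 4.3 therefore gives

$$
\begin{aligned}
N\mathbb EF_\lambda(\mu,\nu)&=\sum_Qs_Q\Big(c_q+\frac\sigma{4\pi}\log\frac{N\rho(x_Q)}\lambda\Big)+O(N^{-\gamma}\log N)\\
&=c_q|M|+\frac\sigma{4\pi}\int_M\log(N\rho)\,dx-\frac{\sigma|M|}{4\pi}\log\lambda+O(N^{-\gamma}\log N).
\end{aligned}
$$

When this is inserted into Proposition 4.1, the terms involving $\log\lambda$ cancel and we obtain (1.4). $\square$
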